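\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\usepackage[mathscr]{euscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathbf X}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\EE}{\mathscr{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eqdef}{\stackrel{\mathrm{def}}{=}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Polylogarithmic dimension reduction for $L_p$, with the sharp exponent when $p>2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix $2<p<\infty$. We prove that every $n$-point subset of $L_p$ embeds with distortion $1+\e$ into a normed space of dimension $O_p((\log n)^{p/2}/\e^p)$. The best previous bound was $\exp(O_{p,\e}((\log n)^{1-2/p}))$. We also prove that the exponent $p/2$ is optimal: some $n$-point subsets of $\ell_p$ require dimension $\gtrsim_p((\log n)/\log\log n)^{p/2}$ for distortion $O(1)$, whatever the norm of the target. This extends to all normed targets a lower bound that Naor and Ren obtained for $\ell_p^m$. The norm in our upper bound depends on the given set. At the price of a larger power of $\log n$, the target can be taken to be $\ell_q^m(\ell_r^m)$ for any prescribed $1\le q<p<r\le\infty$.
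\end{abstract}

\maketitle

\section{Introduction}

Let $(\MM,d)$ be a finite metric space and $D\ge1$. A map $f$ from $\MM$ to a normed space $\X$ has distortion $D$ if, after rescaling, $d(x,y)/D\le\|f(x)-f(y)\|_\X\le d(x,y)$ for all $x,y\in\MM$. Following~\cite{LLR95}, let $\dim_D(\MM)$ be the least dimension of a normed space that admits such a map.

The Johnson--Lindenstrauss (JL) lemma~\cite{JL84} gives $\dim_{1+\e}(\MM)\lesssim(\log n)/\e^2$ for every $n$-point subset $\MM$ of $L_2$. For $n$-point subsets of $L_\infty$, that is, for general metric spaces, the worst case of $\dim_D(\MM)$ is $n^{\Theta(1/D)}$ when $D$ is a large constant~\cite{JLS87,Mat96}. The following theorem determines, up to a power of $\log\log n$, what happens for every exponent between $2$ and $\infty$.\footnote{All spaces are real and logarithms are natural. We write $A\lesssim B$ if $A\le CB$ for a universal constant $C$, and subscripts list the parameters on which $C$ may depend. We put $[N]=\{1,\ldots,N\}$, and $\mathbf e_1,\mathbf e_2,\ldots$ are the coordinate vectors.}

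\begin{theorem}\label{thm:main}
Fix $2<p<\infty$ and an integer $n\ge3$. For every $0<\e\le1$, every $n$-point subset $\MM$ of $L_p$ satisfies:
\begin{equation}\label{eq:upper}
\dim_{1+\e}(\MM)\lesssim_p\frac{(\log n)^{\frac p2}}{\e^p}.
\end{equation}
Conversely, for every $D\ge1$ there is an $n$-point subset $\MM$ of $\ell_p$ such that, for a universal constant $c>0$,
\begin{equation}\label{eq:lower}
\dim_D(\MM)\ge\frac1{D^2}\bigg(\frac{c\log n}{pD^2\log\log n}\bigg)^{\frac p2}.
\end{equation}
\end{theorem}

Thus, for any fixed distortion larger than $1$, the optimal dimension is $(\log n)^{p/2+o(1)}$. Setting $p=2$ in~\eqref{eq:upper} gives the bound of the JL lemma.

\subsection{Dimension reduction outside Hilbert space}
The search for analogs of the JL lemma goes back to~\cite[Problem~3]{JL84}; see the survey~\cite{Nao18}. Linear maps cannot provide one in $\ell_p$ when $p\ne2$~\cite{LMN05}, and for maps from $\ell_1$ to $\ell_1^m$ even nonlinear ones fail~\cite{BC05}. For $2<p<\infty$ there were two advances in 2026.

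Naor and Ren~\cite{NR26} found $n$-point subsets of $\ell_p$ whose $O(1)$-distortion embeddings into $\ell_p^m$ require $m\gtrsim_p((\log n)/(\log\log n)^2)^{p/2}$, and they singled out the lack of any nontrivial positive result as a major challenge. Their sets are Euclidean, so they do embed into a normed space of dimension $O(\log n)$. The bound~\eqref{eq:lower} shows that the exponent $p/2$ persists for every target norm, and it saves a factor of $(\log\log n)^{p/2}$ as well. The bound~\eqref{eq:upper} shows that no larger exponent holds in this generality.

Shortly afterwards, OpenAI~\cite{OAI26} proved that every $n$-point subset of $L_p$ embeds with distortion $1+\e$ into $\ell_p^m$ with $m\le\exp(O_{p,\e}((\log n)^{1-2/p}))$. To our knowledge this was also the best upper bound on $\dim_D(\MM)$, for any fixed $D$.

Theorem~\ref{thm:main} does not improve the upper bound of~\cite{OAI26} for the target $\ell_p^m$ itself, since the norm that we construct depends on $\MM$. However, polylogarithmic dimension can be achieved in a classical space whose exponents are as close to $p$ as one wishes.

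\begin{theorem}\label{thm:mixed}
For every $1\le q<p<r\le\infty$ there is $C=C(p,q,r)$ with the following property. If $n\ge3$ and $0<\e\le1$, then every $n$-point subset of $L_p$ embeds with distortion $1+\e$ into $\ell_q^m(\ell_r^m)$ for some $m\le C((\log n)/\e)^{C}$.
\end{theorem}

\subsection{On the proof of Theorem~\ref{thm:main}}
For each pair of points of $\MM\subseteq\ell_p$, a linear functional of norm $1$ witnesses their distance. To prove~\eqref{eq:upper} we perturb these witnesses so that they lie in a low-dimensional space of Lipschitz functions on $\MM$. Consider a witness that is a single coordinate. If we could erase all coordinates of size less than $\tau$ from every normalized difference of two points, then the resulting vectors would have Euclidean norm at most $\tau^{1-p/2}$, and a random projection would finish the job. The obstacle is that the truncated vectors are no longer the differences of any map.

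The idea of truncating differences and then projecting back onto gradients is from~\cite{OAI26}. The projection that is used there loses a factor of $\log n$, which in our scheme would give the exponent $p-1$. The main new ingredient of~\eqref{eq:upper} is Proposition~\ref{prop:approx}, a nonlinear approximation by Lipschitz functions that loses only $\sqrt{\log n}$ and holds in every $n$-point metric space. It comes from a weak-type estimate for a square function. That estimate builds on the heat kernel entropy bound of~\cite{GGNS26} and the fixed point reweighting of~\cite{OAI26}.

For~\eqref{eq:lower} we use random $k$-dimensional subspaces of $\ell_p^N$, in the spirit of~\cite{BDGJN77}. When $N$ is a small multiple of $k^{p/2}$, such a subspace almost contains the $N$ coordinate vectors, and so do its images under changes of sign. A single $k$-dimensional subspace is no obstruction, but a target that accommodates all of them compatibly must have dimension of order $N$. We enforce compatibility by averaging differences, as in discretization arguments~\cite{Bou87,GNS12}. Only two subspaces need to be compared at a time, which keeps the number of points down to $k^{O(k)}$.

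\section{Proof of Theorem~\ref{thm:main}}

We begin with the lower bound~\eqref{eq:lower}, for which we need two standard facts.

\begin{lemma}\label{lem:signs}
Suppose that $p\ge2$, $D\ge1$ and $k,N\in\N$ satisfy $\sqrt p\,N^{1/p}\le\sqrt k/(20D)$. There is an $N\times k$ matrix $S$ with rows $a_1,\ldots,a_N\in\{-1,1\}^k$ such that, writing $r_j\eqdef\frac1kSa_j-\mathbf e_j$,
\begin{equation}\label{eq:S}
\|S\|_{\ell_2^k\to\ell_p^N}\le4\sqrt k\qquad\text{and}\qquad\frac1N\sum_{j=1}^N\|r_j\|_p\le\frac3{20D}.
\end{equation}
\end{lemma}

\begin{proof}
Let the entries be independent uniform signs. Comparison with a Gaussian matrix and the Chevet--Gordon inequality~\cite{Gor85} give $\E\|S\|_{\ell_2^k\to\ell_p^N}\le\sqrt{\pi/2}\,(\sqrt k+\sqrt p\,N^{1/p})\le\frac43\sqrt k$. The $j$th coordinate of $r_j$ vanishes, and each of the others is an average of $k$ independent signs. So $\E\|r_j\|_p\le N^{1/p}\sqrt{p/k}\le1/(20D)$ by Khintchine's inequality. By Markov's inequality, each estimate in~\eqref{eq:S} fails with probability at most $1/3$.
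\end{proof}

Let $\psi$ be a map from a box in $\Z^\ell$ to a normed space $\X$, and let $\omega$ be uniformly distributed on a smaller box. The \emph{mean derivative} of $\psi$ at $\omega$ is the linear map $U:\R^\ell\to\X$ given by $U\mathbf e_i=\E[\psi(\omega+\mathbf e_i)-\psi(\omega)]$.

\begin{lemma}\label{lem:mean}
Suppose that $\psi$ changes by at most $\Lambda$ under unit steps, and that each side of the range of $\omega$ contains at least $R$ points. Let $v\in\Z^\ell$, and suppose that $\psi$ is defined within $\ell_\infty$ distance $\|v\|_\infty+1$ of that range. Then
\[
\big\|Uv-\E[\psi(\omega+v)-\psi(\omega)]\big\|_\X\le\frac{2\Lambda\|v\|_1^2}{R}.
\]
\end{lemma}

\begin{proof}
Along a shortest lattice path, $\psi(\omega+v)-\psi(\omega)$ is a sum of $\|v\|_1$ terms of the form $\pm(\psi(\omega+v'+\mathbf e_i)-\psi(\omega+v'))$ with $\|v'\|_1\le\|v\|_1$. The total variation distance between the laws of $\omega+v'$ and $\omega$ is at most $\|v'\|_1/R$. Hence the expectation of each term is within $2\Lambda\|v\|_1/R$ of $\pm U\mathbf e_i$.
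\end{proof}

\begin{proof}[Proof of~\eqref{eq:lower}]
Fix an integer $k\ge400pD^2$. Let $N$ be the largest power of $2$ with $\sqrt p\,N^{1/p}\le\sqrt k/(20D)$, and take $S$ from Lemma~\ref{lem:signs}. Let $w_1,\ldots,w_N\in\{-1,1\}^N$ be the columns of a Hadamard matrix, and let $W_s$ be the diagonal matrix with diagonal $w_s$. Put $R=100k^2$ and define:
\[
\MM\eqdef\big\{S\xi+W_sS\zeta:\ s\in[N],\ \ \xi,\zeta\in\Z^k\cap[-R^5,R^5]^k\big\}\subseteq\ell_p^N.
\]
As $N\le k^{p/2}\le k^k$, we have $|\MM|\le k^{C_0k}$ for a universal constant $C_0$.

Suppose that $f:\MM\to\X$ satisfies $\|x-y\|_p/D\le\|f(x)-f(y)\|_\X\le\|x-y\|_p$ for all $x,y\in\MM$. We will show that
\begin{equation}\label{eq:goal}
\dim\X\ge\frac N{100D^2}\ge\frac1{200D^2}\Big(\frac k{400pD^2}\Big)^{\frac p2}.
\end{equation}
This implies~\eqref{eq:lower}. Indeed, take the largest $k$ with $k^{C_0k}\le n$, so that $k\gtrsim(\log n)/\log\log n$, and add arbitrary points to $\MM$. If this $k$ is less than $400pD^2$, then the right hand side of~\eqref{eq:lower} is at most $1$ for small enough $c$.

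Define $\psi_s(\xi,\zeta)=f(S\xi+W_sS\zeta)$ and $\psi(\xi)=f(S\xi)=\psi_s(\xi,0)$. These maps change by at most $\Lambda\eqdef N^{1/p}$ under unit steps. Our error terms will be multiples of
\[
\gamma\eqdef\frac{\Lambda k^2}{R}=\frac\Lambda{100}\le\frac k{100D}.
\]
From now on $\xi$ and $\zeta$ are independent and uniform on $[R^2]^k$ and $[R]^k$, respectively. All points that occur below have coordinates in $[-R^5,R^5]$.

\smallskip
\emph{Step 1: a nondegenerate mean derivative.} Let $U^y$ be the mean derivative of $\psi$ at $y+\xi$, and put $\overline\psi(y)=\E\psi(y+\xi)$. Fix $j\in[N]$. Since $\|\overline\psi(y)-\psi(y)\|_\X\le\Lambda kR^2$ and $\|Sa_j\|_p\ge k$,
\[
\frac1{R^3}\big\|\overline\psi(y+R^3a_j)-\overline\psi(y)\big\|_\X\ge\frac kD-2\gamma.
\]
Split this increment into $R^3$ steps of $a_j$ and apply Lemma~\ref{lem:mean} to each of them to get:
\[
\frac1{R^3}\sum_{l=0}^{R^3-1}\big\|U^{y+la_j}a_j\big\|_\X\ge\frac kD-4\gamma.
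\]
Now let $y$ be uniform on $[R^4]^k$. The laws of $y+la_j$ and $y$ are within $k/R$ in total variation, and always $0\le\|U^ya_j\|_\X\le\Lambda k$. Therefore $\E_y\|U^ya_j\|_\X\ge k/D-5\gamma$. After averaging over $j$, we can fix $y\in[R^4]^k$ for which $U\eqdef U^y$ satisfies:
\begin{equation}\label{eq:U}
\frac1N\sum_{j=1}^N\|Ua_j\|_\X\ge\frac kD-5\gamma.
\end{equation}

\emph{Step 2: compatibility.} Write the mean derivative of $\psi_s$ at $(y+\xi,\zeta)$ as $(u,v)\mapsto U_su+V_sv$, where $U_s,V_s:\R^k\to\X$ are linear. The function $\E\psi_s(\cdot,\zeta)-\psi(\cdot)$ has norm at most $\Lambda kR$, and the laws of $\xi+\mathbf e_i$ and $\xi$ are within $1/R^2$ in total variation. Hence $\|U_s\mathbf e_i-U\mathbf e_i\|_\X\le2\Lambda k/R$, and so $\|U_sa_j-Ua_j\|_\X\le2\gamma$. Next, because $w_s(j)W_s\mathbf e_j=\mathbf e_j$,
\[
\|Sa_j-w_s(j)W_sSa_j\|_p=k\|r_j-w_s(j)W_sr_j\|_p\le2k\|r_j\|_p.
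\]
By Lemma~\ref{lem:mean} for the vector $(a_j,-w_s(j)a_j)\in\Z^{2k}$, we conclude that:
\begin{equation}\label{eq:compatible}
\forall j,s\in[N],\qquad\|Ua_j-w_s(j)V_sa_j\|_\X\le2k\|r_j\|_p+10\gamma.
\end{equation}

We also need a bound on $V_s$. Given $v\in\R^k$ with $\|v\|_2=1$, round $kv$ toward zero to write $v=v'/k+v''$, where $v'\in\Z^k$, $\|v'\|_2\le k$ and $\|v''\|_1\le1$. Lemma~\ref{lem:mean} and~\eqref{eq:S} give:
\begin{equation}\label{eq:V}
\|V_sv\|_\X\le\frac1k\Big(\|Sv'\|_p+\frac{2\Lambda k^3}R\Big)+\Lambda\le4\sqrt k+2\gamma+\Lambda\le5\sqrt k.
\end{equation}

\emph{Step 3: a rank estimate.} Choose $\varphi_j\in\X^*$ of norm $1$ with $\varphi_j(Ua_j)=\|Ua_j\|_\X$. Consider the following matrices, whose rows are indexed by $j\in[N]$ and whose columns are indexed by $(s,i)\in[N]\times[k]$:
\[
\mathsf A_{j,(s,i)}\eqdef w_s(j)S_{ji}\qquad\text{and}\qquad\mathsf B_{j,(s,i)}\eqdef\varphi_j(V_s\mathbf e_i).
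\]
By~\eqref{eq:S}, \eqref{eq:U} and~\eqref{eq:compatible},
\[
\mathrm{Tr}(\mathsf B\mathsf A^*)=\sum_{j,s=1}^Nw_s(j)\varphi_j(V_sa_j)\ge N^2\Big(\frac kD-15\gamma-\frac{3k}{10D}\Big)\ge\frac{N^2k}{2D}.
\]
The rows of a Hadamard matrix are orthogonal, so $\mathsf A\mathsf A^*=Nk\,\mathsf I$. The rank of $\mathsf B$ is at most $\dim\X$, and by~\eqref{eq:V} its Hilbert--Schmidt norm is at most $5N\sqrt k$. Consequently $\mathrm{Tr}(\mathsf B\mathsf A^*)\le\sqrt{\dim\X}\cdot5N\sqrt k\cdot\sqrt{Nk}$, and~\eqref{eq:goal} follows.
\end{proof}

We turn to the upper bound~\eqref{eq:upper}. Let $(\MM,d)$ be an $n$-point metric space. Denote by $\EE$ the set of its pairs of distinct points, each given one fixed orientation. For $e=(x,y)\in\EE$ and a function $f$ from $\MM$ to a vector space, write:
\[
d_e\eqdef d(x,y)\qquad\text{and}\qquad\nabla f(e)\eqdef\frac{f(x)-f(y)}{d_e}.
\]
Functions on $\EE$ of the form $\nabla f$ are called gradients. For $f:\MM\to\R$, a probability measure $\sigma$ on $\EE$ and $s>0$, define:
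\[
\rho_\sigma(f,s)\eqdef\min\big\{\|\nabla(f-a)\|_{L_2(\sigma)}^2:\ a:\MM\to\R,\ \|\nabla a\|_\infty\le s\big\}.
\]
The following proposition is the heart of the matter.

\begin{prop}\label{prop:approx}
For every strictly positive probability measure $\lambda$ on $\EE$ there is a probability measure $\sigma\ge\lambda/2$ such that for every $2<p<\infty$, every $f:\MM\to\R$ and every $\e>0$,
\begin{equation}\label{eq:approx}
\sum_{i\in\Z}2^{i(p-2)}\rho_\sigma(f,\e2^i)\lesssim_p\Big(\frac{\sqrt{\log n}}\e\Big)^{p-2}\|\nabla f\|_{L_p(\sigma)}^p.
\end{equation}
\end{prop}

We first explain how it implies~\eqref{eq:upper}.

\begin{proof}[Proof of~\eqref{eq:upper} assuming Proposition~\ref{prop:approx}]
It suffices to obtain distortion $1+5\e$ for $0<\e\le1/10$. By~\cite{Bal90} we may assume that $\MM\subseteq\ell_p^N$ for some $N\in\N$. Let $f_1,\ldots,f_N:\MM\to\R$ be the coordinate functions. Then $\sum_j|\nabla f_j(e)|^p=1$ for all $e\in\EE$. Let $I$ be the finite set of $i\in\Z$ such that $2^i\le|\nabla f_j(e)|<2^{i+1}$ for some $j$ and $e$.

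Let $\mathscr A$ be the compact convex set of all arrays $a=(a_{ij})_{i\in I,j\in[N]}$ of functions $a_{ij}:\MM\to\R$ that vanish at a fixed base point and satisfy $\|\nabla a_{ij}\|_\infty\le\e2^i$. For $a\in\mathscr A$ define $F_a:\MM\to\R^{I\times[N]}$ by:
\[
F_a\eqdef\Big(2^{\frac{i(p-2)}2}(f_j-a_{ij})\Big)_{i\in I,\,j\in[N]}.
\]
Apply~\eqref{eq:approx} to each $f_j$ and sum over $j$. Since $\lambda\le2\sigma$, there is $\Gamma\ge1$ with $\Gamma^2\lesssim_p(\sqrt{\log n}/\e)^{p-2}$ such that
\[
\min_{a\in\mathscr A}\sum_{e\in\EE}\lambda_e\|\nabla F_a(e)\|_2^2\le\Gamma^2
\]
for every strictly positive probability measure $\lambda$. By continuity the same holds for every probability measure $\lambda$. The sum is convex in $a$ and linear in $\lambda$, so the minimax theorem yields $a\in\mathscr A$ for which $F\eqdef F_a$ satisfies $\|\nabla F(e)\|_2\le\Gamma$ for all $e\in\EE$.

Fix $e\in\EE$ and write $u_j=\nabla f_j(e)$. When $u_j\ne0$, let $i(j)\in I$ be such that $2^{i(j)}\le|u_j|<2^{i(j)+1}$. Define:
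\[
y_e\eqdef\sum_{j:\,u_j\ne0}\mathrm{sign}(u_j)|u_j|^{p-1}2^{-\frac{i(j)(p-2)}2}\mathbf e_{(i(j),j)}\in\R^{I\times[N]}.
\]
Then $\|y_e\|_2^2\le2^{p-2}\sum_j|u_j|^p=2^{p-2}$, and for every $e'\in\EE$,
\begin{equation}\label{eq:pairing}
\langle y_e,\nabla F(e')\rangle=\sum_{j}\mathrm{sign}(u_j)|u_j|^{p-1}\nabla f_j(e')-\sum_{j:\,u_j\ne0}\mathrm{sign}(u_j)|u_j|^{p-1}\nabla a_{i(j)j}(e').
\end{equation}
The first sum lies in $[-1,1]$ by H\"older's inequality, and it equals $1$ when $e'=e$. The absolute value of the second sum is at most $\sum_j|u_j|^{p-1}\e|u_j|=\e$.

The JL lemma and polarization provide a linear map $G:\R^{I\times[N]}\to\R^m$ that preserves all the inner products in~\eqref{eq:pairing} up to an additive error of $\e$, with
\[
m\lesssim\frac{2^{p-2}\Gamma^2\log n}{\e^2}\lesssim_p\frac{(\log n)^{\frac p2}}{\e^p}.
\]
Equip $\R^m$ with the seminorm $\|v\|\eqdef\max_{e\in\EE}|\langle Gy_e,v\rangle|$ and pass to the quotient by its kernel. We have shown that $1-2\e\le\|\nabla(G\circ F)(e')\|\le1+2\e$ for all $e'\in\EE$. So $G\circ F$ has distortion $1+5\e$.
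\end{proof}

To prove Proposition~\ref{prop:approx} we use the heat flow on $\MM$. Given a strictly positive probability measure $\sigma$ on $\EE$, define a probability measure on $\MM$ by $\mu(x)=\frac12\sum_{e\ni x}\sigma_e$. Below, norms and inner products are taken with respect to $\mu$ for functions on $\MM$, and with respect to $\sigma$ for functions on $\EE$. Let $\nabla^*$ be the adjoint of $\nabla$ and put $\Delta=\nabla^*\nabla$, that is,
\[
\Delta f(x)=\frac1{\mu(x)}\sum_{y\ne x}\frac{\sigma_{\{x,y\}}}{d(x,y)^2}\big(f(x)-f(y)\big).
\]
Its kernel consists of the constants. Both $H_t=e^{-t\Delta}$ and $Q_t=e^{-t\sqrt\Delta}$ are symmetric Markov semigroups, and they are related by subordination:
\begin{equation}\label{eq:subordination}
Q_t=\int_0^\infty H_s\,\eta_t(s)\ud s,\qquad\text{where}\qquad\eta_t(s)=\frac{t}{2\sqrt\pi\,s^{3/2}}e^{-\frac{t^2}{4s}}.
\end{equation}
Each $\eta_t$ is a probability density, and $\int_0^\infty t\,\eta_t(s)\ud t=1$ for every $s>0$. Denote the kernels of $H_t$ and $Q_t$ with respect to $\mu$ by $h_t(x,z)$ and $q_t(x,z)$. They are symmetric, and positive for $t>0$.

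We will use two classical results, whose constants do not depend on the semigroup. The first is Stein's Littlewood--Paley inequality~\cite[Chapter~IV]{Ste70}: if $1<q<\infty$ and $g:\MM\to\R$ has mean zero, then
\begin{equation}\label{eq:stein}
\|g\|_q\lesssim_q\bigg\|\Big(\int_0^\infty t\,|\partial_tQ_tg|^2\ud t\Big)^{\frac12}\bigg\|_q.
\end{equation}
The second is that every $\nu:\MM\to[0,\infty)$ satisfies:
\begin{equation}\label{eq:hopf}
\forall s>0,\qquad\mu\Big(\sup_{t>0}Q_t\nu>s\Big)\lesssim\frac{\|\nu\|_1}s.
\end{equation}
Indeed, the Hopf--Dunford--Schwartz theorem~\cite[Section~VIII.7]{DS58} gives this bound for $\sup_T\frac1T\int_0^TH_u\nu\ud u$. That supremum dominates $Q_t\nu$ up to a universal factor, because $\eta_t(u)\lesssim t^{-2}\min\{1,(u/t^2)^{-3/2}\}$.

The function $\Theta(\alpha,\beta)\eqdef(\alpha-\beta)^2/(\alpha+\beta)$ is convex on $(0,\infty)^2$. For $e=(x,y)\in\EE$ define:
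\[
\mathcal I_\sigma(e)\eqdef\frac1{d_e^2}\int_0^\infty\sum_{z\in\MM}\Theta\big(h_t(x,z),h_t(y,z)\big)\mu(z)\ud t.
\]
The next lemma combines the entropy computation of~\cite{GGNS26} with the fixed point argument of~\cite{OAI26}.

\begin{lemma}\label{lem:density}
For every strictly positive probability measure $\lambda$ on $\EE$ there is a probability measure $\sigma\ge\lambda/2$ such that $\mathcal I_\sigma(e)\le\log n$ for all $e\in\EE$.
\end{lemma}

\begin{proof}
Consider first any strictly positive $\sigma$. For $z\in\MM$, the entropy $\int u_t\log u_t\ud\mu$ of $u_t=h_t(\cdot,z)$ decreases from $\log(1/\mu(z))$ to $0$, and its derivative is $-\langle\nabla u_t,\nabla\log u_t\rangle$. The logarithmic mean is at most the arithmetic mean, so $\Theta(\alpha,\beta)\le\frac12(\alpha-\beta)(\log\alpha-\log\beta)$. Therefore:
\begin{equation}\label{eq:entropy}
\sum_{e\in\EE}\sigma_e\mathcal I_\sigma(e)\le\frac12\sum_{z\in\MM}\mu(z)\log\frac1{\mu(z)}\le\frac12\log n.
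\end{equation}

Let $\Sigma$ be the compact convex set of probability measures $\sigma\ge\lambda/2$. On $\Sigma$ the spectral gap of $\Delta$ and the masses $\mu(z)$ are bounded away from zero. As $\Theta(\alpha,\beta)\le|\alpha-\beta|$, the integrand in the definition of $\mathcal I_\sigma(e)$ is bounded and decays exponentially in $t$, uniformly over $\Sigma$. Hence $\mathcal I_\sigma(e)$ is continuous on $\Sigma$. Put $w_e(\sigma)=\sigma_e\mathcal I_\sigma(e)/\log n$. By~\eqref{eq:entropy}, the map
\[
\sigma\mapsto w(\sigma)+\Big(1-\sum_{e\in\EE}w_e(\sigma)\Big)\lambda
\]
sends $\Sigma$ to itself, so it has a fixed point by Brouwer's theorem. At that point $w_e(\sigma)\le\sigma_e$ for all $e$, as required.
\end{proof}

The following bound on the Riesz transform is a graph version of an inequality that was conjectured for manifolds in~\cite{CD03}. We claim no novelty for it. The proof is the obstacle problem argument which, to our knowledge, originates in~\cite{OSS26} for Euclidean space.

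\begin{lemma}\label{lem:riesz}
For every strictly positive $\sigma$, every $1<q\le2$ and every $f:\MM\to\R$ we have $\|\nabla f\|_q\lesssim_q\|\sqrt\Delta f\|_q$.
\end{lemma}

\begin{proof}
Write $A=\sqrt\Delta$. Let $\mathcal R$ be the operator that equals $\nabla A^{-1}$ on functions of mean zero and vanishes on constants. Then $\mathcal RAf=\nabla f$, and $\mathcal R$ is a contraction on $L_2$. By Marcinkiewicz interpolation and splitting into positive and negative parts, it suffices to prove that $\sigma(|\mathcal Rg|>s)\le3\|g\|_1/s$ whenever $g\ge0$. We may assume that $s>\|g\|_1$.

The function $u\mapsto\frac12\langle Au,u\rangle+\langle s-g,u\rangle$ is coercive on the cone $\{u\ge0\}$, because $A$ is positive definite on functions of mean zero and $s-g$ has positive mean. Let $u$ be a minimizer, and put $v=g-Au$ and $\Omega=\{u>0\}$. The optimality conditions say that $v\le s$ everywhere and $v=s$ on $\Omega$. Since $-A$ generates a Markov semigroup, the off-diagonal entries of $A$ are nonpositive. So outside $\Omega$ we have $Au\le0$, whence $v\ge0$. Also $\int v\ud\mu=\|g\|_1$. It follows that $\mu(\Omega)\le\|g\|_1/s$ and $\|v\|_2^2\le s\|g\|_1$.

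Now $\mathcal Rg=\nabla u+\mathcal Rv$, and $\nabla u$ vanishes on every pair that is disjoint from $\Omega$. Hence
\[
\sigma(|\mathcal Rg|>s)\le2\mu(\Omega)+\frac{\|v\|_2^2}{s^2}\le\frac{3\|g\|_1}s.\qedhere
\]
\end{proof}

For the rest of this section, $\sigma$ is the measure from Lemma~\ref{lem:density} and $K\eqdef\sqrt{\log n}$. The next lemma is where the square root is gained.

\begin{lemma}\label{lem:interpolation}
Suppose that $b:\MM\to\R$ and $\phi:\EE\to\R$ satisfy $\Delta b=\nabla^*\phi$. Then, for every $1<q<2$,
\begin{equation}\label{eq:interpolation}
\|\nabla b\|_q^q\lesssim_q\big(K\|\phi\|_1\big)^{2-q}\|\nabla b\|_2^{2(q-1)}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\nabla b\ne0$. Consider the square function $V\eqdef(\int_0^\infty t\,|Q_t\Delta b|^2\ud t)^{1/2}$. Because $\partial_tQ_t\sqrt\Delta\,b=-Q_t\Delta b$, Lemma~\ref{lem:riesz} and~\eqref{eq:stein} give:
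\begin{equation}\label{eq:to V}
\|\nabla b\|_q\lesssim_q\|\sqrt\Delta\,b\|_q\lesssim_q\|V\|_q.
\end{equation}
By the spectral theorem, $\|V\|_2^2=\frac14\|\nabla b\|_2^2$. We claim that also:
\begin{equation}\label{eq:weak}
\forall s>0,\qquad\mu(V>s)\lesssim\frac{K\|\phi\|_1}s.
\end{equation}

Define $\nu(x)=\mu(x)^{-1}\sum_{e\ni x}\sigma_e|\phi(e)|$, so that $\|\nu\|_1=2\|\phi\|_1$. For every $z\in\MM$ we have:
\begin{align*}
Q_t\Delta b(z)&=\sum_{e=(x,y)\in\EE}\sigma_e\phi(e)\frac{q_t(x,z)-q_t(y,z)}{d_e},\\
Q_t\nu(z)&=\sum_{e=(x,y)\in\EE}\sigma_e|\phi(e)|\big(q_t(x,z)+q_t(y,z)\big).
\end{align*}
By Cauchy--Schwarz it follows that $V^2\le Y\cdot\sup_{t>0}Q_t\nu$ pointwise, where
\[
Y(z)\eqdef\sum_{e=(x,y)\in\EE}\frac{\sigma_e|\phi(e)|}{d_e^2}\int_0^\infty t\,\Theta\big(q_t(x,z),q_t(y,z)\big)\ud t.
\]
The convexity of $\Theta$, the formula~\eqref{eq:subordination} and the identity $\int_0^\infty t\,\eta_t(s)\ud t=1$ show that:
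\[
\|Y\|_1\le\sum_{e\in\EE}\sigma_e|\phi(e)|\,\mathcal I_\sigma(e)\le K^2\|\phi\|_1.
\]
If $V(z)>s$, then either $Y(z)>Ks$ or $\sup_tQ_t\nu(z)>s/K$. So~\eqref{eq:weak} follows from Markov's inequality and~\eqref{eq:hopf}.

Put $\alpha=K\|\phi\|_1$ and $\beta=\|\nabla b\|_2^2$. We have shown that $\mu(V>s)\lesssim\min\{\alpha/s,\beta/s^2\}$. Integrating against $qs^{q-1}\ud s$, and splitting at $s=\beta/\alpha$, gives $\|V\|_q^q\lesssim_q\alpha^{2-q}\beta^{q-1}$. Together with~\eqref{eq:to V}, this is~\eqref{eq:interpolation}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:approx}]
Let $P$ be the orthogonal projection of $L_2(\sigma)$ onto the gradients, and let $\mathscr C_s$ be the convex set of gradients that are bounded by $s$ in absolute value. We first show that for every $2<r<\infty$, every $g:\EE\to\R$ and every $s>0$,
\begin{equation}\label{eq:one level}
\mathrm{dist}_{L_2(\sigma)}(Pg,\mathscr C_s)^2\lesssim_r\Big(\frac Ks\Big)^{r-2}\|g\|_r^r.
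\end{equation}

Let $\nabla a$ be the point of $\mathscr C_s$ nearest to $Pg$, and write $Pg-\nabla a=\nabla b$. The linear functional $\langle\nabla b,\cdot\rangle$ attains its maximum over $\mathscr C_s$ at $\nabla a$. So its norm on the space of gradients, viewed as a subspace of $L_\infty(\sigma)$, equals $\langle\nabla b,\nabla a\rangle/s$. By Hahn--Banach there is $\phi:\EE\to\R$ with $\nabla^*\phi=\Delta b$ and $s\|\phi\|_1=\langle\nabla b,\nabla a\rangle$. Hence:
\[
T\eqdef\|\nabla b\|_2^2+s\|\phi\|_1=\langle\nabla b,Pg\rangle=\langle\nabla b,g\rangle.
\]
Let $q=r/(r-1)$. By Lemma~\ref{lem:interpolation} we have $\|\nabla b\|_q^q\lesssim_r(KT/s)^{2-q}T^{q-1}=(K/s)^{2-q}T$. H\"older's inequality now gives:
\[
T\le\|g\|_r\|\nabla b\|_q\lesssim_r\|g\|_r\Big(\frac Ks\Big)^{1-\frac2r}T^{1-\frac1r}.
\]
As $\|\nabla b\|_2^2\le T$, this proves~\eqref{eq:one level}.

Given $f:\MM\to\R$ and $s>0$, put $g=\nabla f$ and decompose it as $g=g'+g''$, where $g'=g\1_{\{K|g|\le s\}}$. Then $\nabla f=Pg'+Pg''$. Apply~\eqref{eq:one level} to $g'$ with $r=p+1$, and use $\|Pg''\|_2\le\|g''\|_2$, to get:
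\[
s^{p-2}\rho_\sigma(f,s)\lesssim_p\sum_{e\in\EE}\sigma_e\bigg(\frac{K^{p-1}|g(e)|^{p+1}}s\1_{\{s\ge K|g(e)|\}}+s^{p-2}|g(e)|^2\1_{\{s<K|g(e)|\}}\bigg).
\]
Sum this over $s\in\{\e2^i\}_{i\in\Z}$. For each $e$, both of the resulting series are geometric, and both are $O_p(K^{p-2}|g(e)|^p)$. Dividing by $\e^{p-2}$ gives~\eqref{eq:approx}.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\section{On the choice of the target space}

Here we prove Theorem~\ref{thm:mixed}. The proof follows the truncate-and-project scheme of~\cite{OAI26}, applied to the Poisson rescaling of coordinates that underlies max-stable sketches~\cite{ST10,And17}. As we do not optimize the exponent, the following consequence of random tree embeddings can replace Proposition~\ref{prop:approx}.

\begin{lemma}\label{lem:trees}
For every $n$-point metric space $\MM$ there is a projection $P$ of $\R^\EE$ onto the gradients whose matrix satisfies $\sum_{e'\in\EE}|P_{ee'}|\lesssim\log n$ for all $e\in\EE$.
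\end{lemma}

\begin{proof}
By~\cite{FRT04,Gup01} there is a random tree $\mathcal T$ with vertex set $\MM$ whose path metric, with edge lengths given by $d$, satisfies $\E d_{\mathcal T}(x,y)\lesssim d(x,y)\log n$ for all $x,y\in\MM$. Let $P_{\mathcal T}g$ be the unique gradient that agrees with $g$ on the edges of $\mathcal T$. The absolute row sum of $P_{\mathcal T}$ at $e=(x,y)$ is $d_{\mathcal T}(x,y)/d_e$. So we may take $P=\E P_{\mathcal T}$.
\end{proof}

The same matrix acts on vector-valued functions on $\EE$. It maps them to gradients and it fixes gradients.

\begin{proof}[Proof of Theorem~\ref{thm:mixed}]
In this proof the implicit constants and the exponents $c_1,c_2>0$ depend only on $p,q,r$. Assume that $\MM\subseteq\ell_p^N$, and for $e=(x,y)\in\EE$ put $u_e=(x-y)/d_e$. Let $\Pi$ be a Poisson process on $[N]\times(0,\infty)$ whose intensity is the product of counting measure and Lebesgue measure. Consider the random linear map
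\[
Z(u)\eqdef\big(u_jt^{-\frac1p}\big)_{(j,t)\in\Pi}.
\]
If $\|u\|_p=1$, then the absolute values of the nonzero entries of $Z(u)$ form a Poisson process on $(0,\infty)$ with intensity $ps^{-p-1}\ud s$. Write $\tn{\cdot}=(\E\|\cdot\|_r^q)^{1/q}$. Then $\kappa\eqdef\tn{Z(u)}>0$ does not depend on the unit vector $u$.

Fix $0<\delta\le1$. The entries of $Z(u)$ of size less than $\delta$ form a vector whose $\tn{\cdot}$ norm is $O(\delta^{1-p/r})$, as seen from the expectation of the $r$th power of its $\ell_r$ norm (this is trivial if $r=\infty$). The entries of size more than $1/\delta$ form a vector whose $\tn{\cdot}$ norm is $O(\delta^{p/q-1})$, as seen from the expectation of the $q$th power of its $\ell_q$ norm. Taking $\delta=1$ shows that $\kappa<\infty$, and more generally that $\|Z(u)\|_r$ has finite moments of all orders less than $p$.

Let $Z_\delta(u)$ be obtained from $Z(u)$ by erasing both of these groups of entries, and then erasing everything if more than $\delta^{-p-1}$ nonzero entries remain. The latter event has probability at most $\delta$. By the above estimates and H\"older's inequality,
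\[
\tn{Z(u)-Z_\delta(u)}\lesssim\delta^{c_1}\qquad\text{and}\qquad\|Z_\delta(u)\|_1\le\delta^{-p-2}.
\]
Using Lemma~\ref{lem:trees}, define a random map $F:\MM\to\ell_1(\Pi)$ by $\nabla F(e)=\sum_{e'}P_{ee'}Z_\delta(u_{e'})$. Since $e\mapsto Z(u_e)$ is a gradient, it is fixed by $P$. Hence there is $H\lesssim\delta^{-p-2}\log n$ such that for all $e\in\EE$,
\begin{equation}\label{eq:F}
\big|\tn{\nabla F(e)}-\kappa\big|\lesssim\delta^{c_1}\log n\qquad\text{and}\qquad\|\nabla F(e)\|_1\le H.
\end{equation}

Next, assign the elements of $\Pi$ independently and uniformly to $m$ buckets. Let $B:\ell_1(\Pi)\to\R^m$ be the linear map that sums the entries in each bucket. We claim that if $\|w\|_1\le1$, then:
\begin{equation}\label{eq:hash}
\E_B\big|\|Bw\|_r-\|w\|_r\big|\lesssim m^{-\frac18\left(1-\frac1r\right)}.
\end{equation}
Write $w=w'+w''$, where $w'$ consists of the entries of size at least $m^{-1/4}$. There are at most $m^{1/4}$ of them, so with probability at least $1-m^{-1/2}$ they fall into distinct buckets, in which case $\|Bw'\|_r=\|w'\|_r$. Both norms are always at most $1$. For the remainder, we have $\|w''\|_r\le m^{-(1-1/r)/4}$ and $\|Bw''\|_r\le\|Bw''\|_2^{1-1/r}$, while $\E_B\|Bw''\|_2^2\le\|w''\|_2^2+\|w''\|_1^2/m\le2m^{-1/4}$. This proves~\eqref{eq:hash}.

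The random variable in~\eqref{eq:hash} is at most $1$, so the same bound holds for its $q$th moment. By~\eqref{eq:F} we deduce that the random map $f=B\circ F:\MM\to\ell_r^m$ satisfies, for all $e\in\EE$,
\[
\big|\tn{\nabla f(e)}-\kappa\big|\lesssim\delta^{c_1}\log n+Hm^{-c_2}\qquad\text{and}\qquad\|\nabla f(e)\|_r\le H.
\]
Let $f_1,\ldots,f_m$ be independent copies of $f$. By Hoeffding's inequality and a union bound, with positive probability:
\[
\forall e\in\EE,\qquad\bigg|\frac1m\sum_{l=1}^m\|\nabla f_l(e)\|_r^q-\tn{\nabla f(e)}^q\bigg|\le2H^q\sqrt{\frac{\log n}m}.
\]
Choose $\delta$ to be a small constant multiple of $(\e/\log n)^{1/c_1}$, and then choose $m$ to be a large constant multiple of a sufficiently large power of $(\log n)/\e$. All of the errors are then small multiples of $\e$, so $(f_1,\ldots,f_m):\MM\to\ell_q^m(\ell_r^m)$ has distortion $1+\e$.
\end{proof}

Theorem~\ref{thm:mixed} shows that $\dim_{1+\e}(\MM)$ is polylogarithmic for $n$-point subsets of $L_p$ throughout the range $1<p<\infty$, but we have not determined the optimal exponent when $1<p<2$. For $p>2$, we do not know whether the factor $(\log\log n)^{p/2}$ that separates~\eqref{eq:upper} from~\eqref{eq:lower} can be removed, nor whether the exponent $p/2$ is attained by a target that does not depend on $\MM$.

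\end{document}
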